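\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\norm}[1]{\|{#1}\|}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bs}{\backslash}
\newcommand{\fl}{\mathcal{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Global Klyachko models]{Global Klyachko models for the automorphic spectrum of the general linear group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
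We show that the mixed (Whittaker-symplectic) periods form a Gelfand model for the full automorphic spectrum of $GL_n$ over a number field. Every irreducible representation in the discrete or continuous spectrum has exactly one non vanishing mixed period, which we compute as an Euler product. The associated Poincar\'e series decompose $L^2(GL_n(F)\bs GL_n(\A))$ into an orthogonal sum. This answers a question of Offen and Sayag. For a family of unitary automorphic representations of $GL_{10}$ outside the $L^2$-spectrum, the same non vanishing is equivalent to the Riemann hypothesis for Hecke $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

A cusp form on $GL_n$ is determined by its Whittaker function. A general square integrable function on the automorphic quotient is not, since the Whittaker integral annihilates the residual spectrum and all Eisenstein series built from it. Over a finite field, the non generic representations are supplied by the mixed models of Klyachko, whose sum contains each irreducible representation exactly once \cite{Kly,IS}. Offen and Sayag proved in \cite{OS1} that each representation in the discrete automorphic spectrum has a non zero mixed period, and that each irreducible unitary representation of a $p$-adic $GL_n$ has a mixed model. They predicted that the second statement has a global analogue which covers the continuous spectrum, leaving open its formulation \cite[\S1.3]{OS1}.

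In this work we formulate and prove such an analogue. It holds at every point of the spectrum, and also for arbitrary smooth square integrable functions. We further show that an extension to all unitarizable automorphic representations would imply the Riemann hypothesis.

We begin with some notation. Let $F$ be a number field, $\A$ its ring of ad\`eles and $\psi$ a non trivial character of $F\bs\A$. For an algebraic group $Y$ put $[Y]=Y(F)\bs Y(\A)$. Write $G_r=GL_r$ and $G=G_n$. Let $N_r$ be the unipotent radical of the standard parabolic subgroup of $G$ of type $(1,\dots,1,n-r)$, and put
\[
\psi_r(u)=\psi(u_{1,2}+\cdots+u_{r-1,r}),\qquad u\in N_r(\A).
\]
For $n=r+2k$ we place $G_{2k}$ in the lower right corner of $G$, and let $Sp(2k)\subset G_{2k}$ be the group of the standard antidiagonal symplectic form. The Klyachko subgroup is $H_{r,2k}=Sp(2k)\ltimes N_r$, and we extend $\psi_r$ to it trivially on $Sp(2k)$.

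\begin{definition}
The $k$th \emph{mixed period} of a function $f$ on $[G]$ is the iterated integral
\[
l_k(f)=\int_{[Sp(2k)]}\Big(\int_{[N_r]}f(uh)\psi_r(u)\,du\Big)dh,\qquad 0\le k\le [\tfrac n2].
\]
\end{definition}

\subsection{The Gelfand model}
By \cite{MW1}, the discrete spectrum of a general linear group consists of the Langlands quotients $L(\sigma,t)$ of $\sigma[\frac{t-1}2]\times\cdots\times\sigma[\frac{1-t}2]$. Here $\sigma$ is unitary cuspidal and $\sigma[x]=\abs{\det}^x\sigma$. By a \emph{datum} we mean a representation
\[
\pi=\pi_1\otimes\cdots\otimes\pi_s,\qquad \pi_i=L(\sigma_i,t_i),
\]
of a standard Levi subgroup of $G(\A)$, where $\sigma_i$ is unitary cuspidal on $G_{r_i}(\A)$. Set
\[
\kappa(\pi)=\sum_{i=1}^s r_i\,[\tfrac{t_i}2].
\]
For $\lambda\in\cc^s$ let $I(\pi,\lambda)=\pi_1[\lambda_1]\times\cdots\times\pi_s[\lambda_s]$, let $I(\pi)=I(\pi,0)$, and let $E(\varphi,\lambda)$ be the Eisenstein series of a $K$-finite $\varphi\in I(\pi)$. The representations $I(\pi)$ are irreducible \cite{Ber,Bar}, and $I(\pi)$ determines $\pi$ up to permutation \cite{JS}. Langlands' spectral decomposition reads
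\begin{equation}\label{eq: langlands}
L^2([G])=\int^\oplus I(\pi)\,d\pi .
\end{equation}
The integral is over data up to permutation, with Lebesgue measure on each family $\pi[\lambda]$, $\lambda\in i\rr^s$. Let $L^2_k$ be the part of \eqref{eq: langlands} on which $\kappa(\pi)=k$.

Let $\norm{g}$ be a height on $[G]$ and put
\[
\norm{f}_\epsilon^2=\int_{[G]}\abs{f(g)}^2\norm{g}^{-\epsilon}dg.
\]
An automorphic form $\phi$ is \emph{almost square integrable} if $\norm{X\phi}_\epsilon<\infty$ for all $\epsilon>0$ and all $X$ in the enveloping algebra of $G(F\otimes\rr)$. This class contains the discrete spectrum, the Eisenstein series at $\lambda\in i\rr^s$ and all their derivatives in $\lambda$.

\begin{theorem}\label{thm: forms}
The mixed periods converge on almost square integrable automorphic forms. Let $V\ne0$ be a subrepresentation of the space of these forms.
\begin{enumerate}
\item Some mixed period is non zero on $V$.
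\item If $V$ is irreducible, then $V\simeq I(\pi)$ for a datum $\pi$, and $l_k$ is non zero on $V$ if and only if $k=\kappa(\pi)$.
\end{enumerate}
Every datum $\pi$ occurs in \textup{(2)}.
\end{theorem}

Let $\Phi$ be a smooth function on $G(\A)$ that transforms on the left by $\bar\psi_r$ under $H_{r,2k}(\A)$ and is compactly supported modulo this group. Its \emph{Poincar\'e series} is the locally finite sum
\[
\Theta_\Phi(g)=\sum_{\gamma\in H_{r,2k}(F)\bs G(F)}\Phi(\gamma g).
\]
We write $R$ for right translation. The next result is the automorphic form of Klyachko's theorem.

\begin{theorem}\label{thm: L2}
\begin{enumerate}
\item The period $l_k$ converges and is continuous on the smooth vectors $f$ of $L^2([G])$. The function $g\mapsto l_k(R(g)f)$ vanishes identically if and only if $f\perp L^2_k$. In particular, these $[\frac n2]+1$ functions determine $f$.
\item The Poincar\'e series attached to $H_{n-2k,2k}$ are square integrable and span a dense subspace of $L^2_k$. Thus the series attached to different $k$ are orthogonal, and together they span a dense subspace of $L^2([G])$.
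\end{enumerate}
\end{theorem}

\subsection{A formula for the period}
Both theorems rest on an explicit formula. Write $t_i=2m_i+\nu_i$ with $\nu_i\in\{0,1\}$. For $i<j$ put
\[
L_{ij}(x)=L(x+\lambda_i-\lambda_j,\sigma_i\times\tilde\sigma_j),\qquad d_l=\abs{m_i-m_j}+2l-1 .
\]
All global $L$-functions include their archimedean factors. Define
\begin{equation}\label{eq: cij}
c_{ij}(\lambda)=c'_{ij}(\lambda)\prod_{l=1}^{\min(m_i,m_j)}
\frac{L_{ij}(\frac{\nu_i-\nu_j}2-d_l)}{L_{ij}(\frac{\nu_i-\nu_j}2+d_l)},
\end{equation}
where
\[
c'_{ij}(\lambda)=\begin{cases}
1 & \nu_j=0,\\
L_{ij}(m_i+m_j+1)^{-1} & \nu_i=\nu_j=1,\\
L_{ij}(m_j-m_i+\frac12)/L_{ij}(m_i+m_j+\frac12) & \nu_i=0,\ \nu_j=1.
\end{cases}
\]

\begin{theorem}\label{thm: formula}
Let $\pi$ be a datum and let $\lambda$ be near $i\rr^s$. Then $l_k(E(\varphi,\lambda))=0$ for $k\ne\kappa(\pi)$. There are a constant $c\neq0$ and meromorphic families of linear forms $\Lambda_v(\lambda)$ on $I(\pi_v,\lambda)$, $\lambda\in\cc^s$, such that for $\varphi=\otimes\varphi_v$
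\begin{equation}\label{eq: main}
l_{\kappa(\pi)}(E(\varphi,\lambda))=c\prod_{i<j}c_{ij}(\lambda)\prod_v\Lambda_v(\varphi_v,\lambda).
\end{equation}
Almost all factors of the last product equal $1$. At every place $v$, the family $\Lambda_v$ is holomorphic and non zero at each $\lambda\in\cc^s$ for which $I(\pi_v,\lambda)$ is irreducible.
\end{theorem}

The last assertion is what allows us to pass from almost all points of the spectrum to all of them. It holds at the archimedean places too, and does not assume the Ramanujan conjecture.

\subsection{Beyond the $L^2$-spectrum}
The local theorem of \cite{OS1} covers complementary series, so one may ask about their global counterparts. Formula \eqref{eq: main} continues $l_k(E(\varphi,\lambda))$ meromorphically to $\cc^s$. Outside the unitary axis we \emph{define} the periods by this continuation; those with $k\ne\kappa(\pi)$ are then zero. For a unitary Hecke character $\chi$ let $\chi_m=\chi\circ\det$ on $G_m(\A)$.

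\begin{theorem}\label{thm: RH}
Let $n=10$, $\pi=\chi_3\otimes1_2\otimes\chi_3\otimes1_2$ and $\lambda=(\alpha,\alpha,-\alpha,-\alpha)$ with $\frac14<\alpha<\frac12$. The Eisenstein series is holomorphic at $\lambda$ and embeds the irreducible unitary representation $I(\pi,\lambda)$ in the space of automorphic forms. The period $l_4$ is holomorphic at $\lambda$, and it vanishes on $I(\pi,\lambda)$ if and only if
\[
L(2\alpha-\tfrac12,\chi)=0.
\]
Hence all these representations have a non zero mixed period if and only if the Riemann hypothesis holds for all Hecke $L$-functions of $F$.
\end{theorem}

\subsection{Some background on the problem}
Klyachko models over a $p$-adic field were introduced by Heumos and Rallis \cite{HR}. After the existence theorem of \cite{OS1}, Offen and Sayag proved uniqueness and disjointness \cite{OS2}, and existence was extended to archimedean fields in \cite{GOSS}.

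The global theory started with the purely symplectic period. Jacquet and Rallis \cite{JR} showed that it vanishes on cusp forms, and Offen \cite{Off1,Off2} treated the residual spectrum. Yamana \cite{Yam} expressed the symplectic period of a unitary Eisenstein series as an intertwining period and determined when it is not identically zero. Lapid and Offen \cite{LO} deduced a description of the symplectic distinguished spectrum, of which the case $2k=n$ of Theorem \ref{thm: L2} is a version. For $0<2k<n$ the previous non vanishing result is that of \cite{OS1}, which is the case $s=1$ of Theorem \ref{thm: forms}. For the period over $Sp(2k)\subset G_{2k+1}$ with no unipotent integration see \cite{LX}.

Our proof uses the formulas of Offen and Yamana and a constant term computation from \cite{OS1}. The idea of moving between orbits by intertwining operators is due to Jacquet, Lapid and Rogawski \cite{JLR}. It was applied to symplectic periods in \cite{Off1} and developed locally in \cite{MOY}. We add two ingredients. The first is a Bessel inequality on the mirabolic subgroup, which makes $l_k$ continuous on smooth vectors of $L^2$. The second is a choice of orbit in a standard module for which every normalizing $L$-factor is finite. Theorem \ref{thm: RH} is in the spirit of Zagier's criterion in terms of toric periods \cite{Zag}.

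\begin{remark}
We give $[Y]$ volume one when $Y$ is unipotent. Other choices of Haar measures affect only non zero constants, such as $c$ in \eqref{eq: main}, which we do not evaluate.
\end{remark}

\section{Convergence of mixed periods}

\subsection{An $L^2$ estimate}
Fix $n=r+2k$.

\begin{proposition}\label{prop: conv}
There are $\epsilon>0$ and a finite subset $\mathcal X$ of the enveloping algebra with the following property. Let $K'$ be a compact open subgroup of $G(\A_f)$. For smooth, right $K'$-invariant $f$ on $[G]$,
\[
\int_{[Sp(2k)]}\Big|\int_{[N_r]}f(uh)\psi_r(u)\,du\Big|\,dh\ll_{K'}\sum_{X\in\mathcal X}\norm{Xf}_\epsilon .
\]
In particular, $\abs{l_k(R(\eta)f)}\ll_\eta\norm{f}_\epsilon\ll\norm{f}_{L^2}$ for $\eta\in C_c^\infty(G(\A))$.
\end{proposition}

For $1\le j\le n$ put $\Gamma_j=N_j(F)G_{n-j}(F)$. Thus $\Gamma_1$ is the stabilizer of the first basis vector $e_1$. For a function $f$ on $\Gamma_1\bs G(\A)$ let
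\[
f_j(g)=\int_{[N_j]}f(ug)\psi_j(u)\,du .
\]

\begin{lemma}\label{lemma: bessel}
If $f\in L^2(\Gamma_1\bs G(\A))$ then $\int_{\Gamma_j\bs G(\A)}\abs{f_j}^2\le\int_{\Gamma_1\bs G(\A)}\abs{f}^2$.
\end{lemma}
\begin{proof}
Let $f'_j(g)=\int_{[N_{j-1}]}f(ug)\psi_j(u)\,du$. This function is left $\Gamma_j$-invariant, and $f_1'=f$. Expand it in a Fourier series along the $j$th row of $N_j$. The constant coefficient is $f_j$. The non trivial characters form one $\Gamma_j$-orbit. The character $\psi(u_{j,j+1})$ has stabilizer $\Gamma_{j+1}$ and coefficient $f'_{j+1}$. Parseval's identity therefore gives
\[
\int_{\Gamma_j\bs G(\A)}|f'_j|^2=\int_{\Gamma_j\bs G(\A)}|f_j|^2+\int_{\Gamma_{j+1}\bs G(\A)}|f'_{j+1}|^2,
\]
the last term being absent for $j=n$. The lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: conv}]
Embed $\rr_{>0}$ in the archimedean id\`eles so that $\abs{x}=x$. Let $A^+$ be the set of elements
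\[
a=\diag(1_r,a_1,\dots,a_k,a_k^{-1},\dots,a_1^{-1}),\qquad a_1\ge\cdots\ge a_k\ge1,
\]
and put $\abs{a}=a_1\cdots a_k$. The modulus characters $\delta$ and $\delta'$ of the Borel subgroups of $G_{2k}$ and $Sp(2k)$ satisfy $\delta(a)^{1/2}=\delta'(a)\abs{a}^{-1}$. By reduction theory, there is a compact set $C_0$ such that the integral to be estimated is
\begin{equation}\label{eq: siegel}
\ll\int_{A^+}\sup_{c\in C_0}\abs{f_r(ac)}\,\delta'(a)^{-1}d^\times a,
\end{equation}
where $f_0=f$. Let $C$ be a compact neighbourhood of $C_0$ in $G(\A)$. We claim that for some $B>0$ and all $\epsilon>0$
\begin{equation}\label{eq: local L2}
\int_C\abs{f_r(ac)}^2dc\ll\delta(a)\abs{a}^{1+B\epsilon}\norm{f}_\epsilon^2 .
\end{equation}
Given the claim, Sobolev's inequality bounds the integrand of \eqref{eq: siegel} by a constant times $\abs{a}^{(B\epsilon-1)/2}\sum_X\norm{Xf}_\epsilon$. This is integrable on $A^+$ when $B\epsilon<1$.

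To prove the claim we count points. For a compact set $\Omega\subset\A$ and $x>0$, any translate of $x\Omega$ contains $O(\max(1,x))$ elements of $F$. Applying this to the matrix entries, we see that $O(\delta(a))$ elements of $G_{2k}(F)$ lie in $N_r(\A)aCC^{-1}a^{-1}$. Also, the image of $N_r(\A)aC$ in $[G]$ has height $O(\abs{a}^B)$ for some $B$. If $r=0$, these two facts give \eqref{eq: local L2}.

Let $r\ge1$. Let $Z$ be the image of $N_r(\A)aC$ in $\Gamma_1\bs G(\A)$, and let $f^\flat=1_Zf$. Then $f^\flat_r=f_r$ on $aC$, and $|f_r^\flat|$ is left $N_r(\A)$-invariant. Therefore
\[
\int_{aC}\abs{f_r}^2=\int_{\Gamma_r\bs G(\A)}|f^\flat_r(g)|^2\sum_{\gamma\in G_{2k}(F)}\operatorname{vol}\{u\in N_r(\A):u\gamma g\in aC\}\,dg .
\]
The sum has $O(\delta(a))$ non zero terms. Each is $O(1)$, since conjugation by $a$ preserves the measure of $N_r(\A)$. By Lemma \ref{lemma: bessel},
\[
\int_{aC}\abs{f_r}^2\ll\delta(a)\int_Z\abs{f}^2 .
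\]
It remains to show that the fibres of $Z\to[G]$ have $O(\abs{a})$ elements. Let $g=uac\in N_r(\A)aC$. A point $\Gamma_1\gamma g$ of $Z$ with $\gamma\in G(F)$ is determined by the vector $\gamma^{-1}e_1\in F^n$. Since $\Gamma_1N_r(\A)a$ fixes $e_1$, this vector lies in $uaCC^{-1}e_1$. As $u$ is upper triangular unipotent, we may count the coordinates of the vector one at a time, starting from the last. This gives $O(a_1\cdots a_k)$ possibilities.
\end{proof}

\subsection{Eisenstein series}
We use the general theory as in \cite{MW2}. The series $E(\varphi,\lambda)$ and the intertwining operators $M(w,\lambda)$ are holomorphic near $i\rr^s$.

\begin{lemma}\label{lemma: eis}
\begin{enumerate}
\item For every $\epsilon>0$ and every $X$, the map $\lambda\mapsto XE(\varphi,\lambda)$ is holomorphic for the norm $\norm{\cdot}_\epsilon$ in a neighbourhood of $i\rr^s$.
\item If $n$ is even, $\int_{[Sp(n)]}E(\varphi,\lambda)$ converges absolutely and is holomorphic wherever $E(\varphi,\lambda)$ is holomorphic and $\abs{\Re(\lambda_i-\lambda_j)}<1$ for all $i,j$.
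\end{enumerate}
\end{lemma}
\begin{proof}
The cuspidal exponents of $E(\varphi,\lambda)$ are the shuffles of the increasing progressions $\lambda_i+\frac{1-t_i}2,\dots,\lambda_i+\frac{t_i-1}2$. Each is the sum of a permutation of $\lambda$, viewed in $\cc^n$, and a real vector with sum zero and non positive partial sums. Let $\delta_0$ be the modulus character of the Borel subgroup of $G$. By \cite[I.4.1, I.4.3]{MW2}, for $a$ in the closed positive chamber, $c$ in a compact set and $\epsilon'>0$,
\[
\abs{XE(\varphi,\lambda)(ac)}\ll\delta_0(a)^{1/2}\norm{a}^{\epsilon'}\max_{w\in S_n}a^{w\Re\lambda}.
\]
The bound is locally uniform in $\lambda$. (Where individual cuspidal components have poles but $E$ does not, apply the maximum principle on a small circle in a generic complex line.) Part (1) follows by integrating over a Siegel set. For part (2) use \eqref{eq: siegel} with $r=0$. The integrand is $O(\abs{a}^{\beta-1}\norm{a}^{\epsilon'})$, where $\beta=\max\abs{\Re(\lambda_i-\lambda_j)}$.
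\end{proof}

By Proposition \ref{prop: conv}, $l_k(E(\varphi,\lambda))$ is holomorphic near $i\rr^s$.

\section{Local mixed functionals}\label{local}

In this section $v$ is any place of $F$, and we write $G$ for $G(F_v)$, and similarly for other groups.

\subsection{Orders and intertwining operators}
Fix a finite set of \emph{labels}, each declared to be either \emph{single} or \emph{paired}. Attach to each label $a$ an irreducible, unitary, generic representation $\rho_a$ of $G_{n_a}$ and a complex variable $z_a$. Let $r$ be the sum of the $n_a$ over the single labels and $k$ their sum over the paired labels, and let $n=r+2k$. A single label $a$ gives one \emph{symbol} $a$. A paired label gives two symbols $a^+$ and $a^-$, with
\[
\rho_{a^\pm}=\rho_a,\qquad z_{a^\pm}=z_a\pm\tfrac12 .
\]
For a total order $o$ on the symbols, let $I_o(z)$ be the product of the $\rho_x[z_x]$ taken in the order $o$. We call $o$ \emph{admissible} if $a^+$ always precedes $a^-$. We call it \emph{nested} if it lists the single symbols first and continues as
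\[
a_1^+,\dots,a_p^+,a_p^-,\dots,a_1^- .
\]
For admissible $o$, let $o^\natural$ be the nested order that agrees with $o$ on the single symbols and on the symbols $a^+$.

Let $o$ be admissible and $o'$ arbitrary. An \emph{inversion} is a pair $(x,y)$ such that $x$ precedes $y$ in $o$ and follows it in $o'$. Let $M_{o'|o}:I_o(z)\to I_{o'}(z)$ be the standard intertwining operator and put
\[
N_{o'|o}=M_{o'|o}\prod_{(x,y)}\frac{L(1+z_x-z_y,\rho_x\times\tilde\rho_y)}{L(z_x-z_y,\rho_x\times\tilde\rho_y)},
\]
the product being over the inversions. We write $\doteq$ for equality up to a nowhere vanishing entire function of $z$. The following facts are standard (\cite[\S I]{MW1}, \cite{Sha}).
\begin{enumerate}
\item[(N1)] $N_{o''|o'}N_{o'|o}\doteq N_{o''|o}$ when $o$ and $o'$ are admissible.
\item[(N2)] Suppose that the $\rho_a$ are square integrable. The rank one factor of $N_{o'|o}$ attached to $(x,y)$ is holomorphic for $\Re(z_x-z_y)\ge0$ and invertible for $\Re(z_x-z_y)=0$. If $\Re(z_x-z_y)>0$ for all inversions, then all the $L$-factors above are finite, and $M_{o'|o}$ is a non zero operator given by a convergent integral.
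\item[(N3)] Every $\rho_a$ is an irreducible product $\delta_1[\alpha_1]\times\cdots\times\delta_l[\alpha_l]$, with $\delta_j$ square integrable and $\frac12>\alpha_1\ge\cdots\ge\alpha_l>-\frac12$. In particular, the rank one factors are holomorphic for $\Re(z_x-z_y)\ge1$.
\end{enumerate}

We now define a $(H_{r,2k},\bar\psi_r)$-equivariant linear form $\Lambda_o$ on $I_o(z)$. Assume first that $o$ is nested. The restriction of a section to $G_r\times G_{2k}$ lies, up to a twist, in the tensor product of two induced representations. On the first factor we have the Jacquet integral $W$, which is entire. On the second we have the closed orbit integral
\[
J(f)=\int_{P'\bs Sp(2k)}\beta(f(h))\,dh .
\]
Here $P'$ is the standard parabolic subgroup of $Sp(2k)$ with Levi subgroup $\prod G_{n_{a_j}}$, and $\beta$ is the form on $\bigotimes(\rho_{a_j}\otimes\rho_{a_j})$ invariant under this Levi subgroup. It is unique up to a scalar. The shifts $\pm\frac12$ are those that make $J$ well defined. Put
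\[
\Lambda_o=\prod_{a<b\text{ single}}L(1+z_a-z_b,\rho_a\times\tilde\rho_b)\cdot(W\otimes J).
\]
For general admissible $o$ put $\Lambda_o=\Lambda_{o^\natural}\circ N_{o^\natural|o}$. For unramified data, with the usual normalizations, $\Lambda_o$ takes the value $1$ on the spherical vector. This follows from the formulas of Gindikin--Karpelevich and Casselman--Shalika.

\begin{lemma}\label{lemma: FE}
For admissible $o$ and $o'$ we have $\Lambda_{o'}\circ N_{o'|o}\doteq\Lambda_o$.
\end{lemma}
\begin{proof}
By (N1) we may assume that both orders are nested and differ by a transposition of two adjacent labels $a,b$. For single labels the assertion is Shahidi's theorem that the local coefficient is, up to sign, the Rankin--Selberg $\gamma$-factor \cite{Sha}.

For paired labels, $J$ factors through the invariant pairing between the product of the blocks $a^+,b^+$ and the product of the blocks $b^-,a^-$. This pairing identifies the second product with the contragredient of the first. The operator $N_{o'|o}$ acts on the first product by the normalized operator from the order $ab$ to the order $ba$. On the second it acts, up to $\doteq$, by the adjoint of the normalized operator from $ba$ to $ab$. By (N1) the pairing is preserved up to $\doteq$.
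\end{proof}

\subsection{The orbit attached to an order}
Let $o$ be admissible. Let $V_0$ be the span of $e_1,\dots,e_r$, so that the quotient by $V_0$ is symplectic. Let $\widehat H$ be the subgroup of the stabilizer of $V_0$ that preserves the form on the quotient. A decomposition of the standard space as $\bigoplus_xV_x$, with $\dim V_x=n_x$, defines two flags. The flag $\fl$ consists of the partial sums in the order $o$, and $\fl'$ consists of those in the order $o^\natural$. Let $Y$ be the variety of the pairs $(\fl',\fl)$ so obtained for which $V_0$ belongs to $\fl'$ and the image of $\fl'$ modulo $V_0$ is self dual.

\begin{lemma}\label{lemma: orbit}
Over any field of characteristic zero, $\widehat H$ acts transitively on $Y$ and the map $(\fl',\fl)\mapsto\fl$ is injective. Each point of $Y$ comes from a decomposition in which, modulo $V_0$, the space $V_{a^\pm}$ pairs only with $V_{a^\mp}$.
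\end{lemma}
\begin{proof}
The space $V_0$ is the sum of the $V_a$ with $a$ single, and $\fl$ and $\fl'$ induce the same flag in it. Now work modulo $V_0$. As $o$ is admissible, the first of the remaining symbols is the same symbol $a_1^+$ in both orders. So $V'=V_{a_1^+}$ is determined by $\fl$. Its orthogonal complement is the sum of all $V_x$ with $x\neq a_1^-$. The flags induced in $V'^\perp/V'$ are those attached to the remaining symbols. By induction, $\fl$ determines $\fl'$.

Replacing any other $V_x$, with $x$ not single, by the graph of a linear map $V_x\to V_{a_1^+}$ changes neither flag. In this way we can make $V_{a_1^-}$ isotropic, and make all the other $V_x$ orthogonal to $V_{a_1^+}\oplus V_{a_1^-}$. Induction gives a decomposition as in the statement. The group $\widehat H$ is transitive on such decompositions.
\end{proof}

The operator $M_{o^\natural|o}$ integrates over the fibres of $(\fl',\fl)\mapsto\fl'$. So if there are no single labels, integration in stages gives
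\begin{equation}\label{eq: orbit}
J(M_{o^\natural|o}f)=\int_{Sp(2k)_\fl\bs Sp(2k)}\beta(f(g_\fl h))\,dh
\end{equation}
for a suitable Haar measure. Here $Sp(2k)_\fl$ is the stabilizer of the flag $\fl$ of a point of $Y$, and $g_\fl$ carries an adapted decomposition, as in the lemma, to the standard one. The identity holds when $\Re(z_x-z_y)$ is large for all inversions. It also holds over $\A$ for cuspidal $\rho_a$, for the same reason.

\subsection{Non vanishing on a standard module}

\begin{proposition}\label{prop: local}
Assume that all $\rho_a$ are square integrable and fix a point $z^0$. There is an admissible order $o_*$ such that:
\begin{enumerate}
\item for every order $o$, the operator $N_{o|o_*}$ is holomorphic and non zero at $z^0$;
\item the linear form $\Lambda_{o_*}$ is holomorphic and non zero at $z^0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Order the symbols by decreasing $\Re z^0_x$. Among symbols with the same real part, put the single ones first, then those of the form $a^+$, and then those of the form $a^-$. Take the last group in the order opposite to that of their partners. This defines $o_*$.

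Holomorphy in (1) follows from (N2). Let $o'$ be the order with decreasing real parts that breaks ties as $o$ does. At $z^0$ the operator $N_{o'|o_*}$ is invertible and $N_{o|o'}$ is non zero, again by (N2). This proves (1).

The inversions from $o_*$ to $o_*^\natural$ are of three kinds:
\begin{itemize}
\item $(a^\pm,b)$ with $b$ single;
\item $(a^-,b^+)$;
\item $(a^-,b^-)$ with $a^+$ preceding $b^+$.
\end{itemize}
By the rule for ties, $\Re(z_x^0-z_y^0)>0$ in each case. Also $\Re(1+z^0_a-z^0_b)\geq1$ for single $a<b$. So all $L$-factors in the definition of $\Lambda_{o_*}$ are finite at $z^0$. Hence $\Lambda_{o_*}$ is holomorphic there, and its value is a non zero multiple of $(W\otimes J)\circ M_{o_*^\natural|o_*}$, with $M_{o_*^\natural|o_*}$ a convergent integral.

Choose $(\fl_0',\fl_0)\in Y$ such that the flag induced in $V_0$ lies in the open Bruhat cell. By Lemma \ref{lemma: orbit}, $Y$ is homeomorphic to the locally closed $\widehat H$-orbit of $\fl_0$. So a section $f$ supported near $\fl_0$ has, on $Y$, a small compact support near $(\fl_0',\fl_0)$. For such $f$ the Jacquet integral is given by its defining integral, and $(W\otimes J)(M_{o_*^\natural|o_*}f)$ is an integral over this small subset of $Y$.

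Choose a smooth section on whose value at $\fl_0$ the integrand does not vanish, and multiply it by a non negative bump function with sufficiently small support. The integral is then non zero. By continuity, $\Lambda_{o_*}$ is also non zero on $K$-finite vectors.
\end{proof}

\section{Global mixed periods}

We use the notation of \S\ref{local} over $\A$, with cuspidal $\rho_a$. The form $\beta$ is then integration over the automorphic quotient of the Levi subgroup of $P'$ modulo its split centre. We need the following properties of $L(x,\sigma\times\tilde\sigma')$ (\cite{JS,MW1,Sha}). It satisfies a functional equation, and it is non zero for $\Re x\ge1$. Its poles are simple, and they occur exactly when $\sigma[x]\simeq\sigma'$ or $\sigma[x-1]\simeq\sigma'$.

\subsection{Symplectic periods}\label{ss: symp}
Let $\pi$ be a datum. List the representations
\[
\sigma_i[\lambda_i+\tfrac{t_i-1}2],\ \sigma_i[\lambda_i+\tfrac{t_i-3}2],\ \dots,\ \sigma_i[\lambda_i+\tfrac{1-t_i}2]
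\]
and call them the $i$th \emph{block}. Group them, starting from the left, into $m_i$ consecutive pairs $a^+,a^-$. If $t_i$ is odd, the last one is single. The concatenation of the blocks is an admissible order $o$, and the exponents define a point $z(\lambda)$. Taking multi-residues of Eisenstein series in each block gives a surjection
\[
E_{-1}:I_o(z(\lambda))\to I(\pi,\lambda).
\]
The operator $M_{o'|o}$ has a simple pole for each inversion of two neighbours in the same block. We denote its multi-residue by $M^{\rm res}_{o'|o}$.

We shall use two results on the period $l_{Sp}=l_{n/2}$ for $n$ even.

\smallskip
(O) (Offen, \cite[Theorem 1.1]{Off1} and \cite{Off2}.) Let $s=1$. If $t_1$ is odd, then $l_{Sp}$ vanishes on $\pi$. If $t_1$ is even, then $l_{Sp}(E_{-1}f)=c\,J(M^{\rm res}_{o^\natural|o}f)$ with $c\ne0$.

\smallskip
(Y) (Yamana, \cite{Yam}.) Let $\lambda\in i\rr^s$. Then $l_{Sp}(E(\varphi,\lambda))=0$ unless every $\pi_i$ lives on a group of even size and has a non zero symplectic period. In that case it is, up to a non zero constant, the meromorphic continuation of
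\begin{equation}\label{eq: yamana}
\int_{S(\A)\bs Sp(n,\A)}\int_{[S]}\varphi_\lambda(g_0mh)\,dm\,dh .
\end{equation}
Here $g_0$ represents the open $Sp(n)$-orbit on the flag variety, consisting of the flags of non degenerate subspaces, and $S\simeq\prod Sp(r_it_i)$ is its stabilizer. The integral converges when all $\Re(\lambda_i-\lambda_{i+1})$ are large.

\smallskip
By Lemma \ref{lemma: eis}(2), statement (Y) remains true for generic $\lambda$ with $\abs{\Re(\lambda_i-\lambda_j)}<1$.

\begin{lemma}\label{lemma: symp}
Let $\lambda$ be generic with $\abs{\Re(\lambda_i-\lambda_j)}<1$. If some $t_i$ is odd, then $l_{Sp}(E(\varphi,\lambda))=0$. If all $t_i$ are even, then for a constant $c\neq0$
\[
l_{Sp}(E(E_{-1}f,\lambda))=c\,J(M^{\rm res}_{o^\natural|o}f).
\]
\end{lemma}
\begin{proof}
The vanishing is immediate from (O) and (Y). Assume that all $t_i$ are even. Let $o'$ be obtained from $o$ by nesting each block separately. Insert (O) in the inner integral of \eqref{eq: yamana}. The result is the right hand side of \eqref{eq: orbit} for the order $o'$, applied to $M^{\rm res}_{o'|o}f$. Indeed, the flag attached to $o'$ refines a flag of non degenerate subspaces, and its stabilizer is the product of the groups $P'$ of the blocks.

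Every inversion from $o'$ to $o'^\natural=o^\natural$ involves two different blocks, taken in their given order. So \eqref{eq: orbit} applies when all $\Re(\lambda_i-\lambda_{i+1})$ are large, and gives $J(M_{o^\natural|o'}M^{\rm res}_{o'|o}f)$. The lemma follows by meromorphic continuation.
\end{proof}

\subsection{Proof of Theorem \ref{thm: formula}}
Let $n=r+2k$, and let $Q$ be the standard parabolic subgroup of type $(r,2k)$. The period $l_k$ is obtained by taking the constant term along $Q$, followed by the Whittaker integral on $G_r$ and $l_{Sp}$ on $G_{2k}$. We may assume that $\lambda\in i\rr^s$ is generic.

By the constant term formula (\cite[II.1.7]{MW2}, and \cite[\S6]{BL} for non cuspidal data),
\begin{equation}\label{eq: const}
E(\varphi,\lambda)_Q=\sum_bE^Q(M(w_b,\lambda)\varphi_b,w_b\lambda).
\end{equation}
The sum is over $b=(b_1,\dots,b_s)$ with $0\le b_i\le t_i$ and $\sum b_ir_i=r$. The section $\varphi_b$ is a constant term of $\varphi$, and takes values in
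\[
\bigotimes_i\Big(L(\sigma_i,b_i)[\tfrac{b_i-t_i}2]\otimes L(\sigma_i,t_i-b_i)[\tfrac{b_i}2]\Big).
\]
The permutation $w_b$ moves the first factor of each pair into $G_r$.

Since $L(\sigma,b)$ is not generic for $b\ge2$, the Whittaker integral kills the term $b$ unless all $b_i\le1$. In the remaining terms, the Eisenstein series on $G_{2k}$ has parameters with real parts in $\{0,\frac12\}$. By Lemma \ref{lemma: symp}, its symplectic period vanishes unless all $t_i-b_i$ are even. So only the term $b=(\nu_1,\dots,\nu_s)$ survives, and it is present only when $k=\kappa(\pi)$. This proves the first assertion.

Let $k=\kappa(\pi)$ and $\varphi=E_{-1}f$. We apply \cite[Lemma 1]{OS1} in each odd block. It states that the constant term of $E_{-1}f$ along the parabolic subgroup of type $(r_i,2m_ir_i)$ is obtained by applying to $f$ the residue of the operator that moves the single symbol to the front, and then taking multi-residues in the remaining symbols. The operator $M(w_b,\lambda)$ commutes with these multi-residues and moves all single symbols to the far left. The Whittaker integral of the resulting cuspidal Eisenstein series on $G_r$ is the global Jacquet integral $W$. With Lemma \ref{lemma: symp} we obtain
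\[
l_k(E(E_{-1}f,\lambda))=c\,(W\otimes J)(M^{\rm res}_{o^\natural|o}f).
\]
The right hand side is an Euler product. It equals a non zero constant times $\prod_v\Lambda_{o,v}(f_v)$ times the following factors:
\begin{itemize}
\item $L(z_x-z_y,\rho_x\times\tilde\rho_y)/L(1+z_x-z_y,\rho_x\times\tilde\rho_y)$, or its residue, for each inversion $(x,y)$ from $o$ to $o^\natural$;
\item $L(1+z_a-z_b,\rho_a\times\tilde\rho_b)^{-1}$ for each two single labels $a<b$.
\end{itemize}

An inversion within a block contributes a non zero constant, since $z_x-z_y$ is then a positive integer. Now consider two blocks $i<j$. The paired labels of the $i$th block have $z_a-\lambda_i\in\frac{\nu_i}2+\{m_i-1,m_i-3,\dots,1-m_i\}$. Paired labels $a$ in block $i$ and $b$ in block $j$ give the inversions $(a^-,b^+)$ and $(a^-,b^-)$. Together these contribute $L_{ij}(x-1)/L_{ij}(x+1)$, where $x=z_a-z_b-\lambda_i+\lambda_j$. Telescoping over the longer block gives the product over $l$ in \eqref{eq: cij}.

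If $\nu_j=1$, the single symbol of block $j$, whose exponent is $\lambda_j-m_j$, also passes the $2m_i$ paired symbols of block $i$. This contributes
\[
\frac{L_{ij}(m_j-m_i+\frac{1+\nu_i}2)}{L_{ij}(m_i+m_j+\frac{1+\nu_i}2)} .
\]
If $\nu_i=1$ as well, the numerator cancels the factor $L_{ij}(1+m_j-m_i)^{-1}$ coming from the two single labels. In all cases we get $c'_{ij}$. Thus, for a new constant $c\neq0$,
\begin{equation}\label{eq: cusp formula}
l_k(E(E_{-1}f,\lambda))=c\prod_{i<j}c_{ij}(\lambda)\prod_v\Lambda_{o,v}(f_v).
\end{equation}

It remains to study the local factors. Fix $v$ and $\lambda^0\in\cc^s$. Let $\bar o$ be obtained from $o$ by reversing each block. By \cite[I.11]{MW1}, the image of the local operator $N_{\bar o|o}$ is $I(\pi_v,\lambda)$. This operator is the local component of $E_{-1}$.

Decompose each $\sigma_{i,v}$ as in (N3). Replace each label $a$ by labels $a_1,\dots,a_l$ carrying $\delta_1,\dots,\delta_l$, with $z_{a_j}=z_a+\alpha_j$. In the orders $o$ and $\bar o$ make the following replacements:
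\begin{itemize}
\item a single symbol $a$ by $a_1,\dots,a_l$;
\item a symbol $a^+$ by $a_1^+,\dots,a_l^+$;
\item a symbol $a^-$ by $a_l^-,\dots,a_1^-$.
\end{itemize}
The product in (N3) is irreducible, so the induced representations do not change. By integration in stages and the multiplicativity of $L$-factors, $\Lambda_o$ and $N_{\bar o|o}$ change only by non zero constants.

Let $o_*$ be the order given by Proposition \ref{prop: local} at the point $z(\lambda^0)$. By Lemma \ref{lemma: FE} and (N1),
\begin{equation}\label{eq: two}
\Lambda_o\circ N_{o|o_*}\doteq\Lambda_{o_*},\qquad N_{\bar o|o}N_{o|o_*}\doteq N_{\bar o|o_*}.
\end{equation}
These identities may be restricted to the points $z(\lambda)$. Indeed, in $\Lambda_o$ and $N_{\bar o|o}$ the inversions within a block have differences with positive real part, and the differences between blocks vary with $\lambda$.

The first identity shows that $\Lambda_{o,v}$ is not identically zero in $\lambda$, for every $v$. The left hand side of \eqref{eq: cusp formula} depends only on $E_{-1}f$. It follows that $\Lambda_{o,v}$ factors through a meromorphic family $\Lambda_v(\lambda)$ on $I(\pi_v,\lambda)$. This proves \eqref{eq: main}. By \eqref{eq: two},
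\[
\Lambda_v(\lambda)\circ q(\lambda)\doteq\Lambda_{o_*}(z(\lambda)),\qquad q(\lambda)=N_{\bar o|o_*}(z(\lambda)).
\]
Here $q(\lambda)$ is holomorphic near $\lambda^0$, takes values in $I(\pi_v,\lambda)$, and is non zero at $\lambda^0$. If $I(\pi_v,\lambda^0)$ is irreducible, then $q(\lambda^0)$ is surjective. Hence $q(\lambda)$ has a holomorphic right inverse near $\lambda^0$ on each $K$-type. Since $\Lambda_{o_*}$ is holomorphic and non zero at $z(\lambda^0)$, so is $\Lambda_v$ at $\lambda^0$. \qed

\subsection{Proof of Theorem \ref{thm: forms}}
Convergence follows from Proposition \ref{prop: conv}. Let $\pi$ be a datum. By the functional equation of Eisenstein series we may reorder it so that the odd $t_i$ come first. Let $W_\pi$ be the group of permutations $w$ with $\pi_{w(i)}=\pi_i$ for all $i$, and put
\[
D(\lambda)=\prod_{i<j,\ \pi_i=\pi_j}(\lambda_i-\lambda_j),\qquad E^*(\varphi,\lambda)=D(\lambda)^{-1}E(\varphi,\lambda).
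\]
We need this normalization because $E(\varphi,0)$ is zero when $W_\pi\neq1$. For cuspidal data this is the sign computed in \cite{KS}. In general we read it off from the period.

\begin{proposition}\label{prop: leading}
We have $M(w,0)=\sgn(w)$ for $w\in W_\pi$, and $E^*(\varphi,\lambda)$ is holomorphic at $\lambda=0$. The map $\varphi\mapsto E^*(\varphi,0)$ embeds $I(\pi)$ in the space of almost square integrable forms. The period $l_k$ is non zero on its image if and only if $k=\kappa(\pi)$.
\end{proposition}
\begin{proof}
Consider \eqref{eq: cij} at $\lambda=0$. The case $\nu_i=0$, $\nu_j=1$ does not occur. So the arguments in the numerator are at most $-\frac12$, and those in the denominator are at least $1$. The argument $1$ occurs exactly when $t_i=t_j$, and then it occurs once. Hence $c_{ij}$ is a unit at $\lambda=0$ if $\pi_i\ne\pi_j$, and is $\lambda_i-\lambda_j$ times a unit if $\pi_i=\pi_j$. By Theorem \ref{thm: formula},
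\[
l_{\kappa(\pi)}(E(\varphi,\lambda))=D(\lambda)\,\ell(\varphi,\lambda),
\]
where $\ell$ is holomorphic at $0$ and $\ell(\cdot,0)\ne0$.

Let $w=(i\,j)\in W_\pi$. The functional equation $E(M(w,\lambda)\varphi,w\lambda)=E(\varphi,\lambda)$ gives
\[
\ell(M(w,\lambda)\varphi,w\lambda)=-\ell(\varphi,\lambda).
\]
For imaginary $\lambda$ with $\lambda_i=\lambda_j$, the operator $M(w,\lambda)$ is a scalar, because $I(\pi,\lambda)$ is irreducible. If $\lambda$ is small, this scalar must be $-1$. The formula for $M(w,0)$ follows for all $w\in W_\pi$, since transpositions generate.

The functional equation now shows that $E(\varphi,\lambda)$ vanishes on the hyperplane $\lambda_i=\lambda_j$. So $E^*$ is holomorphic at $0$, also for the norms of Lemma \ref{lemma: eis}. We conclude that $l_{\kappa(\pi)}(E^*(\varphi,0))=\ell(\varphi,0)$, and that the other periods vanish. In particular $E^*(\cdot,0)$ is non zero, hence injective.
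\end{proof}

Theorem \ref{thm: forms} follows from this proposition and the next lemma.

\begin{lemma}
Every non zero subrepresentation $V$ of the space of almost square integrable automorphic forms contains $E^*(I(\pi),0)$ for some datum $\pi$.
\end{lemma}
\begin{proof}
By Franke's theorem \cite[Theorem 14]{Fra}, every almost square integrable automorphic form is a finite sum of derivatives at $\lambda=0$ of Eisenstein series $E(\varphi,\lambda)$ attached to data. Inequivalent data are separated by unramified Hecke operators \cite{JS}. So $V$ contains a form $\phi\ne0$ which is such a sum for a single $\pi$. Let $S$ be a finite set of places, containing the archimedean ones, outside which all the sections involved are spherical.

Put $T(\lambda)=\abs{W_\pi}^{-1}\sum_{w\in W_\pi}\sgn(w)M(w,\lambda)$. By Proposition \ref{prop: leading}, $T(0)=1$, so $T(\lambda)$ is invertible near $0$ on each $K$-type. Moreover $T(w\lambda)\sgn(w)M(w,\lambda)=T(\lambda)$. Hence
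\[
E^\flat(\varphi,\lambda)=E^*(T(\lambda)^{-1}\varphi,\lambda)
\]
is $W_\pi$-invariant in $\lambda$. Let $\mathcal O$ be the ring of $W_\pi$-invariant germs at $0$, let $\mm$ be its maximal ideal, and let $\mathcal D$ be the space of linear forms on $\mathcal O$ that kill a power of $\mm$. Applying such forms to $E^\flat$ defines a map from $I(\pi)^{K^S}\otimes\mathcal D$ to automorphic forms. The form $\phi$ is the image of some $\xi\ne0$. The spherical Hecke algebra $\mathcal H^S$ acts on this tensor product through a homomorphism $\mathcal H^S\to\mathcal O$.

We claim that $\mathcal H^S$ surjects onto $\mathcal O/\mm^N$ for all $N$. It suffices to treat $N=2$. Let $C$ run over the $W_\pi$-orbits in $\{1,\dots,s\}$, and let $c_{C,v}$ be the common Satake parameter of the $\pi_{i,v}$, $i\in C$. The power sums $p_{C,l}=\sum_{i\in C}\lambda_i^l$, $1\le l\le\abs{C}$, form a basis of $\mm/\mm^2$, and the higher ones lie in $\mm^2$. For $v\notin S$ and $j\ge1$, some Hecke operator acts by $\sum_C\tr(c_{C,v}^j)\sum_{i\in C}q_v^{-j\lambda_i}$. If the claim fails, there are constants $b_{C,l}$, not all zero, with
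\[
\sum_{C,l}b_{C,l}\,(j\log q_v)^l\,\tr(c^j_{C,v})=0\qquad\text{for all } j\ge1,\ v\notin S.
\]
The functions $j\mapsto j^l\alpha^j$ are linearly independent. So for each $l$, each $v\notin S$ and each $\alpha$, the multiplicities of $\alpha$ in the $c_{C,v}$ satisfy the linear relation with coefficients $b_{C,l}$. These multiplicities are integers, so there is also a non trivial relation with integer coefficients. This gives two different multisets of representations $L(\sigma,t)$ with the same Satake parameters outside $S$. By \cite{JS} they have the same cuspidal support. This is impossible, since a multiset of centred segments is determined by its support. The claim follows.

Take $N$ maximal with $\mm^N\xi\ne0$. Elements of $\mm^N\xi$ are killed by $\mm$, so they have the form $\varphi\otimes(\text{evaluation at }0)$. By the claim, some Hecke operator sends $\phi$ to $E^\flat(\varphi,0)=E^*(\varphi,0)$ with $\varphi\ne0$. Since $I(\pi)$ is irreducible, the lemma follows.
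\end{proof}

\begin{corollary}
Let $V$ be an irreducible representation in the space of almost square integrable automorphic forms, and let $v$ be any finite place. Then $l_k$ is non zero on $V$ if and only if $V_v$ has the Klyachko model attached to $H_{n-2k,2k}$. In this case $l_k$ is factorizable on $V$.
\end{corollary}
\begin{proof}
Let $V\simeq I(\pi)$. By the main local theorem of \cite{OS1}, $V_v$ has the model with $k=\kappa(\pi)$, and by \cite{OS2} it has no other. Factorizability follows from \eqref{eq: main}.
\end{proof}

\subsection{Proof of Theorem \ref{thm: L2}}
Convergence and continuity follow from Proposition \ref{prop: conv}. The same proposition shows that
\[
Z_k=\{f\in L^2([G]):l_k(R(\eta)f)=0\text{ for all }\eta\in C_c^\infty(G(\A))\}
\]
is a closed invariant subspace. A smooth vector $f$ lies in $Z_k$ if and only if $l_k(R(g)f)=0$ for all $g$. We show that $Z_k=(L^2_k)^\perp$.

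Consider a wave packet $f=\int b(\lambda)E(\varphi,\lambda)\,d\lambda$, where $b$ is a bounded, measurable, compactly supported function on $i\rr^s$. By Lemma \ref{lemma: eis} the integral converges for the norm $\norm{\cdot}_\epsilon$. So Proposition \ref{prop: conv} gives
\begin{equation}\label{eq: packet}
l_k(R(\eta)f)=\int b(\lambda)\,l_k(R(\eta)E(\varphi,\lambda))\,d\lambda .
\end{equation}
If $\kappa(\pi)\ne k$, this vanishes by Theorem \ref{thm: formula}, first for $K$-finite $\eta$ and then for all $\eta$ by continuity. These wave packets span a dense subspace of $(L^2_k)^\perp$. Hence $(L_k^2)^\perp\subset Z_k$.

The decomposition \eqref{eq: langlands} is multiplicity free. So the closed invariant subspace $Z_k\cap L^2_k$ is the part of \eqref{eq: langlands} over a measurable set of data. Suppose that it is non zero. Then for some $\pi$ with $\kappa(\pi)=k$, it contains all wave packets with $b$ supported in a fixed set of positive measure. By \eqref{eq: packet}, the analytic functions $l_k(R(\eta)E(\varphi,\lambda))$ vanish on a set of positive measure, hence identically. This contradicts Theorem \ref{thm: formula}, and proves (1).

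For (2), write $\bar\Phi(g)=\int_{H_{r,2k}(\A)}\eta(xg)\bar\psi_r(x)\,dx$ with $\eta\in C_c^\infty(G(\A))$. For $f\in C_c^\infty([G])$, unfolding gives
\[
\int_{[G]}f\,\overline{\Theta_\Phi}=l_k(R(\eta)f).
\]
The right hand side is bounded by a constant times $\norm{f}_{L^2}$. So $\Theta_\Phi\in L^2([G])$, and the identity extends to all $f\in L^2([G])$. As $\eta$ is arbitrary, the orthogonal complement of the Poincar\'e series is $Z_k=(L^2_k)^\perp$. \qed

\subsection{Proof of Theorem \ref{thm: RH}}
At each place, $I(\pi_v,\lambda)$ is the product of the complementary series $\chi_3[\alpha]\times\chi_3[-\alpha]$ and $1_2[\alpha]\times1_2[-\alpha]$. It is therefore irreducible and unitary \cite{Tad,Vog}. By Theorem \ref{thm: formula}, all $\Lambda_v$ are holomorphic and non zero at $\lambda$.

Let $\zeta$ be the completed zeta function of $F$. Here $\kappa(\pi)=4$ and all $m_i$ equal $1$, so \eqref{eq: cij} gives
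\begin{gather*}
c_{12}=c_{34}=\frac{L(-\frac12,\chi)}{L(\frac32,\chi)},\qquad
c_{13}=\frac{\zeta(2\alpha-1)}{\zeta(2\alpha+1)\zeta(2\alpha+3)},\qquad
c_{24}=\frac{\zeta(2\alpha-1)}{\zeta(2\alpha+1)},\\
c_{23}=\frac{L(2\alpha-\frac32,\chi^{-1})}{L(2\alpha+\frac52,\chi^{-1})},\qquad
c_{14}=\frac{L(2\alpha-\frac12,\chi)}{L(2\alpha+\frac32,\chi)}.
\end{gather*}
All the arguments lie outside the closed critical strip, except $2\alpha-\frac12\in(0,\frac12)$. This proves the assertion on $l_4$. Replacing $\chi$ by $\chi\abs{\cdot}^{iy}$, we reach every point $x$ with $0<\Re x<\frac12$. The functional equation then gives the equivalence with the Riemann hypothesis.

It remains to show that $E(\cdot,\lambda)$ is holomorphic and injective. For holomorphy it suffices to consider the constant term along the Borel subgroup \cite[I.4.10]{MW2}. This is a sum over the shuffles of the four increasing progressions of exponents. Each term is obtained from the Borel constant term of $\varphi$ by an intertwining operator. Exponents $x$ and $y$ from different blocks differ by a non integer. So the normalized local operators are holomorphic, and none of the global $L$-functions involved has a pole.

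We must still rule out zeros in the denominators. For blocks $i<j$, each inversion $(x,y)$ contributes $L(x-y)/L(x-y+1)$, where $L$ is the relevant Hecke $L$-function. Suppose that $t_i\ge t_j$. For fixed $y$, the inverted $x$ form a final interval of block $i$. The product over them telescopes, and its denominator is $L(x_{\max}-y+1)$. If $t_i<t_j$ we telescope over $y$ instead, and the denominator is $L(x-y_{\min}+1)$. In both cases the argument is at least $1$, because $\lambda_i\ge\lambda_j$. So $E$ is holomorphic at $\lambda$.

Finally, the ten exponents are distinct. Hence the term of the trivial shuffle, which is injective in $\varphi$, cannot be cancelled by the others. \qed

\end{document}
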